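\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp rates in domains of finite type]{Sharp convergence rates and Lipschitz boundary data for homogenization in domains of finite type}
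\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study elliptic systems whose coefficients and Dirichlet data both oscillate periodically at scale $\e$. In a smooth domain of type $k$, in any dimension, we prove that the homogenization error in $L^2$ is $O(\e^{1/k}|\ln\e|^{1/2})$ and that this bound, logarithm included, is optimal. If two principal curvatures are nonzero at each boundary point, the error is $O(\e^{1/2})$, which is also optimal. We further prove that the homogenized boundary data is Lipschitz in every smooth domain and need not be $C^1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain and let $0<\e\le1/2$. We study the Dirichlet problem
\begin{equation}\label{DP}
\left\{\begin{aligned}
\cL_\e u_\e&=0&&\text{in }\Omega,\\
u_\e(x)&=f(x,x/\e)&&\text{on }\pO,
\end{aligned}\right.
\end{equation}
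for $u_\e:\Omega\to\R^m$, where $\cL_\e=-\dv(A(x/\e)\nabla)$ and $A=(a_{ij}^{\alpha\beta})$ with $1\le i,j\le d$ and $1\le\alpha,\beta\le m$. Repeated indices are summed. Our standing assumptions are ellipticity,
\begin{equation}\label{ell}
\lambda|\zeta|^2\le a_{ij}^{\alpha\beta}(y)\zeta_i^\alpha\zeta_j^\beta\le\lambda^{-1}|\zeta|^2\qquad\text{for all }\zeta\in\R^{m\times d},
\end{equation}
with a fixed $\lambda\in(0,1)$, together with periodicity and smoothness,
\begin{equation}\label{smooth}
A\in C^\infty(\T^d),\qquad f\in C^\infty(\pO\times\T^d;\R^m),\qquad \T^d=\R^d/\Z^d .
\end{equation}
No symmetry of $A$ is required.

Problem \eqref{DP} governs the boundary layer in two-scale expansions \cite{BLP}. For strictly convex domains (all principal curvatures positive), G\'erard-Varet and Masmoudi \cite{GM12} proved that $u_\e$ converges in $L^2(\Omega)$, at an algebraic rate, to the solution of
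\begin{equation}\label{HP}
\left\{\begin{aligned}
\cL_0u_0&=0&&\text{in }\Omega,\\
u_0&=\bar f&&\text{on }\pO.
\end{aligned}\right.
\end{equation}
Here $\cL_0$ is the homogenized operator, and $\bar f(x)$ is an average of $f(x,\cdot)$ with a weight that depends on $A$ and on the outer unit normal $n(x)$; see \eqref{fbar}. Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} and Shen and Zhuge \cite{SZ18} improved the rate in such domains to
\begin{equation}\label{old}
\norm{u_\e-u_0}_{L^2(\Omega)}\le C_\delta
\begin{cases}\e^{\frac14-\delta},&d=2,\\ \e^{\frac12-\delta},&d\ge3,\end{cases}
\end{equation}
for every $\delta>0$. These exponents match the upper bounds for constant coefficients due to Aleksanyan, Shahgholian and Sj\"olin \cite{ASS}, who also proved sharpness for $d\ge4$.

Zhuge \cite{Z} replaced convexity by the following condition. Near $x_0\in\pO$, write $\pO$ as the graph of a function $\phi$ over the tangent plane, so that $\phi(0)=0$ and $\nabla\phi(0)=0$.

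\begin{definition}
Let $k\ge2$. The domain $\Omega$ is of \emph{type $k$} if for each $x_0\in\pO$ some derivative of $\phi$ of order between $2$ and $k$ is nonzero at $0$.
\end{definition}

For domains of type $k$, the main theorem of \cite{Z} gives the rate $\e^{\alpha^*/2-\delta}$, with an explicit exponent satisfying $\alpha^*/2\le\frac1{4(k-1)}$. It also gives $\bar f\in W^{1,q}(\pO)$ for $q<\frac{d-1}{2(d-1)(k-1)-1}$. For constant coefficients the rate $\e^{1/(2k)}$ is obtained there, and the optimal rate for oscillating coefficients is left as a problem. The regularity of $\bar f$ was later raised to $W^{1,q}$ for all $q<\infty$ by Shen and Zhuge \cite{SZ20}; see also Feldman and Zhang \cite{FZ} for H\"older continuity. To our knowledge these are the best results available.

Our main theorem determines the optimal rate and reaches the endpoint $q=\infty$.

\begin{theorem}\label{main}
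Assume \eqref{ell} and \eqref{smooth}, and let $\Omega$ be a bounded smooth domain of type $k$. Then $\bar f\in W^{1,\infty}(\pO)$ and
\begin{equation}\label{rate}
\norm{u_\e-u_0}_{L^2(\Omega)}\le C\e^{1/k}|\ln\e|^{1/2},
\end{equation}
where $C$ depends only on $d,m,k,A,f$ and $\Omega$.
\end{theorem}

The exponent in \eqref{rate} is twice the one obtained in \cite{Z} for constant coefficients. For strictly convex planar domains it replaces $1/4$ in \eqref{old} by $1/2$. Thus the exponent $1/4$, which has been described as optimal, is not optimal in $L^2$.

We deduce Theorem \ref{main} from an estimate that needs no geometric hypothesis. It bounds the error by a quantity that does not involve the operator.

\begin{theorem}\label{general}
Assume \eqref{ell} and \eqref{smooth}, and let $\Omega$ be any bounded smooth domain. Then the function $\bar f$ in \eqref{fbar} is Lipschitz on $\pO$, and for every $N$,
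\begin{equation}\label{transfer}
\norm{u_\e-u_0}_{L^2(\Omega)}\le C\e^{1/2}+C_N\sum_{\xi\in\Z^d\setminus\{0\}}|\xi|^{-N}\norm{e^{2\pi i\xi\cdot x/\e}}_{H^{-1/2}(\pO)}.
\end{equation}
\end{theorem}

To state further consequences, fix $\mu>0$ and define the Diophantine function
\[
\varkappa(n)=\inf_{\xi\in\Z^d\setminus\{0\}}|\xi|^\mu\,|(I-n\otimes n)\xi|.
\]
A unit vector is \emph{rational} if it is parallel to an element of $\Z^d$.

\begin{theorem}\label{more}
Under the assumptions of Theorem \ref{general}, the following hold.

(i) If $d\ge3$ and at least two principal curvatures are nonzero at each point of $\pO$, then $\norm{u_\e-u_0}_{L^2(\Omega)}\le C\e^{1/2}$.

(ii) If $(\varkappa\circ n)^{-1}\in L^{p,\infty}(\pO)$ for some $p>0$, then $\norm{u_\e-u_0}_{L^2(\Omega)}\le C_b\,\e^{b}$ whenever $0<b\le\frac12$ and $b<\frac{pd}{4(d-1)}$.

(iii) If the points with rational normal form a null set in $\pO$, then $u_\e\to u_0$ in $L^2(\Omega)$.
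\end{theorem}

Part (i) removes the loss $\delta$ from \eqref{old} for $d\ge3$; in \cite{AKMP} this was not expected to be possible for merely smooth $A$ and $f$. Part (ii) improves the second theorem of \cite{Z}, which has the same hypothesis and gives exponents below $\min\{\frac12,\frac p4\}$. For constant coefficients, a statement like (iii) is in \cite{KLSh}.

Theorem \ref{main} and Theorem \ref{more}(i) cannot be improved.

\begin{theorem}\label{sharp}
(i) For all $d\ge2$ and $k\ge2$ there is a bounded smooth domain of type $k$, strictly convex if $d=k=2$, with the following property. For \emph{every} $A$ satisfying \eqref{ell} and \eqref{smooth}, and for $f(x,y)=(\cos2\pi y_d,0,\dots,0)$, there is $c>0$ such that
\[
\norm{u_\e-u_0}_{L^2(\Omega)}\ge c\,\e^{1/k}|\ln\e|^{1/2}\qquad\text{for all small }\e.
\]

(ii) Under the hypothesis of Theorem \ref{more}(iii), if $f$ is not independent of $y$, then $\norm{u_\e-u_0}_{L^2(\Omega)}\ge c\,\e^{1/2}$ for all small $\e$.

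(iii) For $m=2$ and $\Omega$ the unit ball, there are $A$ and $f$ satisfying \eqref{ell} and \eqref{smooth} for which $\bar f\notin C^1(\pO)$.
\end{theorem}

We now describe the proof. In \cite{GM12,AKMP,SZ18,Z} the boundary is cut into pieces, each of which is replaced by a hyperplane with a Diophantine normal. We make no such decomposition. Instead we compare the problem, at every boundary point, with the half-space problem for the normal at that same point. This produces a density $\rho(\theta,n)$ on $\T^d\times\bS^{d-1}$, and the argument has three steps.

First, a duality argument shows that, up to $O(\e^{1/2})$, the error is comparable to the $H^{-1/2}(\pO)$ norm of the oscillating part of $f(x,x/\e)\cdot\rho(x/\e,n(x))$. Second, we show that $\rho$ is smooth in $\theta$ uniformly in $n$, and that its Fourier coefficients are Lipschitz in $n$. These coefficients are then multipliers on $H^{-1/2}(\pO)$, which gives \eqref{transfer}. The main new estimate is Lemma \ref{L1}: the gradient of a half-space solution is integrable in the distance to the boundary, uniformly over all normals. Third, we estimate the $H^{-1/2}$ norm of a single exponential. Working in this norm, rather than with pointwise bounds on Poisson integrals, is what doubles the exponent.

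Several ingredients come from earlier work. The lifting of half-space problems to $\T^d\times\R_+$ is due to \cite{GM11,GM12}. We write it in coordinates in which the coefficients do not depend on the depth; for scalar equations these coordinates and the associated Dirichlet-to-Neumann map are used by Moskow \cite{Mo}. The density and the formula for $\bar f$ are those of \cite{Pr,AKMP}. Lemma \ref{smoothU} extends to all orders a first-order bound from \cite{SZ20}. Lemma \ref{point} is a pointwise version of the local expansion in \cite{AKMP}, with an inscribed domain as in \cite{Z}. Lemma \ref{H1} is due to Kenig, Lin and Shen \cite{KLS13}. Oscillatory surface integrals with Sobolev amplitudes were treated by duality, for Robin problems, in \cite{GZ}.

Section 2 collects the results that we quote. Section 3 treats exponentials on hypersurfaces, and Section 4 treats the half-space problem. The reduction to the boundary is carried out in Section 5. Section 6 proves the theorems above and gives an application to higher order convergence.

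\section{Preliminaries}

We write $e_j$ and $e^\beta$ for the standard bases of $\R^d$ and $\R^m$, and set $P_j^\beta(x)=x_je^\beta$. For $X,Y\in\R^{m\times d}$ let $AX\cdot Y=a_{ij}^{\alpha\beta}X_j^\beta Y_i^\alpha$, and let $n\cdot AX\in\R^m$ have components $n_ia_{ij}^{\alpha\beta}X_j^\beta$. The adjoint coefficients are $a_{ij}^{*\alpha\beta}=a_{ji}^{\beta\alpha}$, so that $AX\cdot Y=A^*Y\cdot X$. A star marks objects built from $A^*$, and every result stated for $A$ also holds for $A^*$. We put $A_\e(x)=A(x/\e)$. Constants never depend on $\e$, nor on the direction $n$ of a half-space.

The corrector $\chi_j^\beta$ is the periodic solution with mean zero of $\cL_1(P_j^\beta+\chi_j^\beta)=0$. The homogenized operator is $\cL_0=-\dv(\widehat A\nabla)$, where
\[
\widehat A\nabla P_j^\beta=\int_{\T^d}A\nabla(P_j^\beta+\chi_j^\beta).
\]
Recall that $\widehat A$ is elliptic and that $\widehat{A^*}=(\widehat A)^*$. The $m\times m$ matrix $\widehat A(n)=(\widehat a_{ij}^{\alpha\beta}n_in_j)$ is therefore invertible for $n\in\bS^{d-1}$. The Dirichlet corrector $\Phi_{\e,j}^\beta$ solves $\cL_\e\Phi_{\e,j}^\beta=0$ in $\Omega$ and equals $P_j^\beta$ on $\pO$.

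We use the following estimates of Avellaneda and Lin \cite{AL}; see also \cite{Shen}.

\begin{theorem}\label{AL}
Let $\mathcal O$ be a bounded smooth domain, and let $u\in C(\overline{\mathcal O})$ solve $\cL_\e u=0$ in $\mathcal O$. Then, for $x\in\mathcal O$,
\begin{gather}
|u(x)|\le C\int_{\partial\mathcal O}\frac{\dist(x,\partial\mathcal O)}{|x-y|^d}\,|u(y)|\,d\sigma(y),\label{Poisson}\\
|u(x)|+\dist(x,\partial\mathcal O)\,|\nabla u(x)|\le C\norm{u}_{L^\infty(\partial\mathcal O)},\label{maxp}
\end{gather}
and $C$ is unchanged when $\mathcal O$ is translated. Moreover,
\begin{equation}\label{Phi}
\norm{\nabla\Phi_{\e,j}^\beta}_{L^\infty(\Omega)}\le C,\qquad\norm{\Phi_{\e,j}^\beta-P_j^\beta}_{L^\infty(\Omega)}\le C\e.
\end{equation}
\end{theorem}

For $n\in\bS^{d-1}$, define the operator
\[
D_n=\nabla_\theta-n\,\partial_t
\]
on functions of $(\theta,t)\in\T^d\times[0,\infty)$, and consider the problem
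\begin{equation}\label{lift}
\left\{\begin{aligned}
-D_n\cdot\big(A(\theta)D_nU\big)&=0&&\text{in }\T^d\times(0,\infty),\\
U(\cdot,0)&=g&&\text{on }\T^d.
\end{aligned}\right.
\end{equation}
For $s\in\R$, the function
\begin{equation}\label{slice}
u^s(x)=U(x,\,s-x\cdot n)
\end{equation}
satisfies $\nabla u^s(x)=(D_nU)(x,s-x\cdot n)$. Hence it solves $\cL_1u^s=0$ in $\{x\cdot n<s\}$, with boundary values $g$. Every point $(\theta,t)$ has the form $(x,s-x\cdot n)$ for some $x$ and $s$.

The next theorem is due to G\'erard-Varet and Masmoudi \cite{GM11,GM12}. It is stated in this generality in \cite[Theorem 2.1, Remark 2.2 and Lemma 2.3]{SZ20}, where the unknown is $V(\theta,t)=U(\theta-tn,t)$.

\begin{theorem}\label{GM}
(i) Let $H$ be any half-space and let $u\in C^\infty(\overline H)$ solve $\cL_1u=0$. If $|u(x)|\le C_0(1+\dist(x,\partial H))^{1/2}$ for some $C_0$, then $\sup_H|u|\le C\sup_{\partial H}|u|$, with $C$ independent of $H$ and $C_0$.

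(ii) For every $n\in\bS^{d-1}$ and $g\in C^\infty(\T^d;\R^m)$, problem \eqref{lift} has a smooth solution $U$ such that $D_nU$ and all of its derivatives belong to $L^2(\T^d\times\R_+)$.
\end{theorem}

Finally, we record the multiplier estimate
\begin{equation}\label{mult}
\norm{\psi h}_{H^{-1/2}(\pO)}\le C\norm{\psi}_{C^{3/4}(\pO)}\norm{h}_{H^{-1/2}(\pO)}.
\end{equation}
By duality it suffices to prove the same bound in $H^{1/2}$. That bound follows from the Gagliardo form of the norm, because $|x-y|^{3/2-d}$ is integrable in $y$ over $\pO$, uniformly in $x$.

\section{Oscillating exponentials on hypersurfaces}

Throughout this section $S=\pO$, $\omega\in\bS^{d-1}$ and $\tau\ge2$.

\subsection{Hypersurfaces of finite type}

\begin{proposition}\label{typek}
If $\Omega$ is of type $k$, then, uniformly in $\omega$,
\[
\norm{e^{i\tau\omega\cdot x}}_{H^{-1/2}(S)}\le C\tau^{-1/k}(\ln\tau)^{1/2}.
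\]
\end{proposition}

\begin{proof}
Fix a point of $S$, and let $\phi(z)$, $z\in\R^{d-1}$, be the local graph there. For some $2\le j\le k$, the homogeneous Taylor term of $\phi$ of degree $j$ is a nonzero polynomial. After rotating the tangent plane we may assume that $\partial_1^j\phi(0)\ne0$. On a small cube $Q$ around $0$ we then have $|\partial_1^j\phi|\ge c$ and $|\nabla\phi|\le1/4$. Finitely many such patches cover $S$. It is therefore enough to estimate in $H^{-1/2}(\R^{d-1})$ the function
\[
g=\psi e^{i\tau\varphi},\qquad\varphi(z)=\omega'\cdot z+\omega_d\phi(z),
\]
where $\psi\in C_c^\infty(Q)$ is fixed and $\omega=(\omega',\omega_d)$ in the rotated coordinates.

If $|\omega_d|\le1/2$, then $|\nabla\varphi|\ge1/2$ on $Q$. Writing $e^{i\tau\varphi}=(i\tau)^{-1}|\nabla\varphi|^{-2}\nabla\varphi\cdot\nabla e^{i\tau\varphi}$, we get $\norm g_{H^{-1}}\le C\tau^{-1}$. Since $\norm g_{L^2}\le C$, interpolation gives $\norm g_{H^{-1/2}}\le C\tau^{-1/2}$.

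If $|\omega_d|>1/2$, let $\widehat g(\eta,z'')$ be the Fourier transform of $g$ in $z_1$, where $z=(z_1,z'')$. Because $j\ge2$, the $j$-th derivative in $z_1$ of the phase $\tau\varphi-\eta z_1$ has modulus at least $c\tau/2$ for every $\eta$. Van der Corput's lemma \cite[VIII.1.2]{Stein} gives $|\widehat g(\eta,z'')|\le C\tau^{-1/k}$. We use this for $|\eta|\le\tau$, and Plancherel's theorem for $|\eta|>\tau$:
\[
\norm g_{H^{-1/2}}^2\le C\iint\frac{|\widehat g(\eta,z'')|^2}{1+|\eta|}\,d\eta\,dz''\le C\tau^{-2/k}\ln\tau+C\tau^{-1}.\qedhere
\]
\end{proof}

\subsection{Sublevel set conditions}
Let
\[
a_\omega(x)=|(I-n(x)\otimes n(x))\,\omega|=|\nabla_S(\omega\cdot x)|.
\]
This function takes values in $[0,1]$ and is Lipschitz on $S$, uniformly in $\omega$.

\begin{proposition}\label{sublevel}
Let $p>0$ and $K\ge1$, and suppose that $\sigma\{a_\omega\le t\}\le Kt^p$ for $0<t\le1$. If $0<b\le\frac12$ and $b<\frac{pd}{4(d-1)}$, then
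\[
\norm{e^{i\tau\omega\cdot x}}_{H^{-1/2}(S)}\le CK\tau^{-b},\qquad C=C(S,p,b).
\]
\end{proposition}

\begin{proof}
Choose $q$ with $\max\{\frac12,\frac{2b}p\}\le\frac1q<\frac d{2(d-1)}$. By the Sobolev embedding, $L^q(S)\subset H^{-1/2}(S)$. Write $a=a_\omega$ and $\varphi=\omega\cdot x$, and let $2^J\le\tau^{1/2}<2^{J+1}$. Take a partition of unity $1=\zeta_*+\sum_{j=0}^J\zeta_j$ by nonnegative smooth functions of $a$, such that $\zeta_*$ is supported in $\{a\le2^{-J}\}$, $\zeta_j$ is supported in $\{2^{-j-1}\le a\le2^{1-j}\}$, and $|\nabla_S\zeta_j|\le C2^j$. Put
\[
X_j=\frac{\zeta_je^{i\tau\varphi}}{i\tau a^2}\nabla_S\varphi,\qquad r_j=\dv_SX_j-\zeta_je^{i\tau\varphi}.
\]
Then $|X_j|\le C2^j/\tau$ and $|r_j|\le C4^j/\tau\le C$. Both functions are supported in a set of measure at most $CK2^{-jp}$. Hence
\begin{gather*}
\norm{\dv_SX_j}_{H^{-1/2}}\le C\norm{X_j}_{L^2}^{1/2}\norm{\dv_SX_j}_{L^2}^{1/2}\le CK\tau^{-1/2}2^{j(1-p)/2},\\
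\norm{r_j}_{L^q}\le CK\tau^{-1}2^{j(2-2b)},\qquad\norm{\zeta_*}_{L^q}\le CK\tau^{-b}.
\end{gather*}
The bounds for $r_j$ sum to at most $CK\tau^{-b}$. The bounds for $\dv_SX_j$ sum to at most $CK\tau^{-1/2}$ if $p>1$, and to at most $CK\tau^{-(1+p)/4}\ln\tau$ if $p\le1$. In the latter case $b<p/2\le(1+p)/4$, so the proof is complete.
\end{proof}

\begin{remark}\label{weak}
Suppose only that $\sigma\{a_\omega=0\}=0$. Then the smooth functions supported in $\{a_\omega>0\}$ are dense in $L^2(S)$. An integration by parts against such functions shows that $e^{i\tau\omega\cdot x}\to0$ weakly in $L^2(S)$ as $\tau\to\infty$. By compactness, the convergence is strong in $H^{-1/2}(S)$.
\end{remark}

\section{Half-space problems and the boundary density}

\subsection{Estimates that are uniform in the normal}

\begin{lemma}\label{smoothU}
Problem \eqref{lift} has exactly one bounded smooth solution $U=U_{n,g}$. It satisfies $D_nU\in L^2(\T^d\times\R_+)$ and, for every $j\ge0$,
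\begin{equation}\label{Cj}
\norm U_{C^j(\T^d\times[0,\infty))}\le C_j\norm g_{C^{2j+1}(\T^d)}.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from Theorem \ref{GM}(i) and \eqref{slice}. Let $U$ be given by Theorem \ref{GM}(ii), and write $D=D_n$. We have $\frac d{dt}U(\theta-tn,t)=-(n\cdot DU)(\theta-tn,t)$, and likewise for each derivative of $U$. By the Sobolev embedding on $\T^d$ and the Cauchy--Schwarz inequality, $U$ and each of its derivatives are therefore $O((1+t)^{1/2})$.

The coefficients in \eqref{lift} do not depend on $t$. Thus $U_j=\partial_t^jU$ solves the same system, with data $g_j=U_j(\cdot,0)$. For a function $h$ on $\T^d$, let $|h|_l$ be the largest sup norm of a derivative of $h$ of order at most $l$, taken along unit vectors orthogonal to $n$. Apply Theorem \ref{GM}(i) to the functions \eqref{slice} built from $U_j$, and then the Schauder estimates on balls and half-balls of unit size. This gives
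\begin{equation}\label{Schauder}
\sum_{|\nu|\le l}\norm{D^\nu U_j}_{L^\infty}\le C_l\,|g_j|_{l+1}.
\end{equation}

We claim that the left side of \eqref{Schauder} is at most $C_{j,l}\norm g_{C^{l+2j+1}}$ for all $j$ and $l$. For $j=0$ this is \eqref{Schauder} itself. For $j\ge1$, the identity $n\cdot\nabla_\theta=\partial_t+n\cdot D$ gives
\[
g_j=(n\cdot\nabla)^jg-\sum_{i<j}\binom ji(n\cdot D)^{j-i}U_i\Big|_{t=0}.
\]
Also $v\cdot\nabla_\theta=v\cdot D$ when $v\perp n$. By induction on $j$,
\[
|g_j|_{l+1}\le C\norm g_{C^{j+l+1}}+C\sum_{i<j}\norm g_{C^{(l+1+j-i)+2i+1}}\le C\norm g_{C^{l+2j+1}},
\]
which proves the claim. Since $\nabla_\theta=D+n\partial_t$, estimate \eqref{Cj} follows.
\end{proof}

We shall use Green's identity in the following form. Let $U=U_{n,g}$ and $T\ge0$. Let $W$ be smooth and bounded on $\T^d\times[T,\infty)$, with $|D_nU||D_nW|$ integrable there. Then
\begin{equation}\label{Green}
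\int_T^\infty\!\!\int_{\T^d}AD_nU\cdot D_nW\,d\theta\,dt=\int_{\T^d}(n\cdot AD_nU)\cdot W\Big|_{t=T}\,d\theta.
\end{equation}
To see this, integrate by parts over $T<t<R$. The term at $t=R$ tends to zero along a sequence $R\to\infty$, because $W$ is bounded and $D_nU\in L^2$.

The pointwise bound \eqref{maxp} suggests only the decay $|D_nU|\le C/t$, which just fails to be integrable. The next lemma gains integrability from the smoothness in $\theta$.

\begin{lemma}\label{L1}
For every $n\in\bS^{d-1}$, the solution $U=U_{n,g}$ satisfies
\[
\int_0^\infty\norm{D_nU(\cdot,t)}_{L^2(\T^d)}\,dt\le C\norm g_{C^{2d+3}(\T^d)}.
\]
\end{lemma}

\begin{proof}
Write $D=D_n$, $M=\norm g_{C^{2d+3}}$ and $\kappa_\xi=|(I-n\otimes n)\xi|$, and let
\[
\cE(T)=\int_T^\infty\norm{DU(\cdot,t)}_{L^2(\T^d)}^2\,dt.
\]
By \eqref{Cj}, the Fourier coefficients of $U$ in $\theta$ satisfy
\begin{equation}\label{decay}
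|\widehat U(\xi,t)|\le CM|\xi|^{-d-1}\qquad\text{for all }\xi\ne0\text{ and }t\ge0.
\end{equation}

\textbf{Step 1: Comparison with a harmonic extension.} For $t\ge T$, let
\[
Z(\theta,t)=\sum_{\xi\in\Z^d}\widehat U(\xi,T)\,e^{2\pi i\xi\cdot(\theta+(t-T)n)}\,e^{-2\pi\kappa_\xi(t-T)}.
\]
This function is real, smooth and bounded, and it equals $U$ at $t=T$. On the term with index $\xi$, the operator $D$ acts as multiplication by the vector $2\pi\big(i(I-n\otimes n)\xi+\kappa_\xi n\big)$. Hence
\[
\int_T^\infty\!\!\int_{\T^d}|DZ|^2=2\pi\sum_\xi\kappa_\xi|\widehat U(\xi,T)|^2.
\]
Taking $W=U-Z$ in \eqref{Green} and using ellipticity, we obtain
\begin{equation}\label{energy}
\cE(T)\le C_0\sum_\xi\kappa_\xi|\widehat U(\xi,T)|^2.
\end{equation}
In particular $\cE(1)\le CM^2$.

\textbf{Step 2: Decay from one scale to the next.} Let $K=8C_0$ and $T\le t\le2T$. If $\kappa_\xi>K/T$, then $\kappa_\xi\le(T/K)\kappa_\xi^2$. Since $(I-n\otimes n)D=(I-n\otimes n)\nabla_\theta$, we also have $\sum_\xi\kappa_\xi^2|\widehat U(\xi,t)|^2\le\norm{DU(\cdot,t)}_{L^2}^2$. So \eqref{energy} and \eqref{decay} give
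\[
\cE(2T)\le\cE(t)\le\frac T8\norm{DU(\cdot,t)}_{L^2}^2+CM^2\sum_{0<\kappa_\xi\le K/T}\kappa_\xi|\xi|^{-2d-2}.
\]
On averaging over $t\in[T,2T]$, the first term on the right becomes at most $\cE(T)/8$. With $q_j=(2^j\cE(2^j))^{1/2}$, it follows that
\begin{equation}\label{iter}
q_{j+1}\le\frac12q_j+CM\sum_{0<2^j\kappa_\xi\le K}(2^j\kappa_\xi)^{1/2}|\xi|^{-d-1}.
\end{equation}

\textbf{Step 3: Summation.} For each fixed $\xi$, the sum of $(2^j\kappa_\xi)^{1/2}$ over those $j$ with $2^j\kappa_\xi\le K$ is at most $4K^{1/2}$, however small $\kappa_\xi$ is. Summing \eqref{iter} over $0\le j<J$ gives
\[
\sum_{j=0}^Jq_j\le q_0+\frac12\sum_{j=0}^Jq_j+CM,
\]
and so $\sum_{j\ge0}q_j\le CM$. By the Cauchy--Schwarz inequality, the integral of $\norm{DU(\cdot,t)}_{L^2}$ over $[2^j,2^{j+1}]$ is at most $q_j$. The integral over $[0,1]$ is at most $CM$ by \eqref{Cj}.
\end{proof}

\subsection{Dependence on the normal}
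For $\varphi,g\in C^\infty(\T^d;\R^m)$, define the Dirichlet-to-Neumann form
\[
\Lambda_n(\varphi,g)=\int_{\T^d}\varphi\cdot\big(n\cdot A^*D_nU^*_{n,g}\big)\Big|_{t=0}\,d\theta.
\]

\begin{proposition}\label{DtN}
For all $n,\tilde n\in\bS^{d-1}$,
\[
|\Lambda_n(\varphi,g)-\Lambda_{\tilde n}(\varphi,g)|\le C|n-\tilde n|\,\norm\varphi_{C^{2d+3}}\norm g_{C^{2d+3}}.
\]
\end{proposition}

\begin{proof}
Let $U=U^*_{n,g}$, $\widetilde U=U^*_{\tilde n,g}$ and $W=U_{\tilde n,\varphi}$. All double integrals below are over $\T^d\times\R_+$, and they converge absolutely by Lemmas \ref{smoothU} and \ref{L1}. By \eqref{Green} for $U$ and for $\widetilde U$,
\[
\Lambda_n(\varphi,g)=\iint AD_nW\cdot D_nU,\qquad\Lambda_{\tilde n}(\varphi,g)=\iint AD_{\tilde n}W\cdot D_{\tilde n}\widetilde U.
\]
Since $U-\widetilde U$ vanishes at $t=0$, identity \eqref{Green} for $W$ allows us to replace $\widetilde U$ by $U$ in the second integral. Subtracting, we find
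\[
\Lambda_n(\varphi,g)-\Lambda_{\tilde n}(\varphi,g)=\iint A(D_n-D_{\tilde n})W\cdot D_nU+\iint AD_{\tilde n}W\cdot(D_n-D_{\tilde n})U.
\]
Now $D_n-D_{\tilde n}=(\tilde n-n)\partial_t$, so the right side is bounded by
\[
C|n-\tilde n|\big(\norm{\partial_tW}_{L^\infty}\norm{D_nU}_{L^1}+\norm{D_{\tilde n}W}_{L^1}\norm{\partial_tU}_{L^\infty}\big).
\]
Each of $U$ and $W$ appears in $L^1$ only through the gradient belonging to its own normal. Lemmas \ref{smoothU} and \ref{L1} therefore apply and finish the proof.
\end{proof}

\subsection{The homogenized boundary data}
For $1\le\beta\le m$, put
\begin{equation}\label{Psi}
\Psi_n^\beta(\theta,t)=-te^\beta+n_j\big(\chi_j^{*\beta}(\theta)-U^*_{n,\chi_j^{*\beta}}(\theta,t)\big).
\end{equation}
This function solves \eqref{lift} with $A^*$ in place of $A$, and it vanishes at $t=0$. The \emph{boundary density} is its conormal derivative,
\begin{equation}\label{rho}
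\rho^\beta(\theta,n)=n\cdot A^*(\theta)D_n\Psi_n^\beta(\theta,0)\in\R^m.
\end{equation}
For $x\in\pO$, define $G(x,\theta)\in\R^m$ and its Fourier coefficients by
\[
G^\beta(x,\theta)=f(x,\theta)\cdot\rho^\beta(\theta,n(x)),\qquad G_\xi(x)=\int_{\T^d}G(x,\theta)e^{-2\pi i\xi\cdot\theta}\,d\theta.
\]
The homogenized boundary data is
\begin{equation}\label{fbar}
\bar f(x)=\widehat A(n(x))^{-1}G_0(x).
\end{equation}
Since $D_n\Psi_n^\beta$ is normal at $t=0$, this is the formula of \cite{AKMP,Z}.

\begin{proposition}\label{coeff}
The function $\bar f$ is Lipschitz on $\pO$, and for every $N$,
\begin{equation}\label{Gxi}
\norm{G_\xi}_{C^{3/4}(\pO)}\le C_N(1+|\xi|)^{-N}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{smoothU}, $\rho^\beta(\cdot,n)$ is bounded in every $C^j(\T^d)$, uniformly in $n$. Hence $\norm{G_\xi}_{L^\infty}\le C_N(1+|\xi|)^{-N}$ for all $N$. Next,
\[
\int_{\T^d}\varphi\cdot\rho^\beta(\cdot,n)=n_j\int_{\T^d}\varphi\cdot\big(n\cdot A^*\nabla(P_j^\beta+\chi_j^{*\beta})\big)-n_j\Lambda_n(\varphi,\chi_j^{*\beta}).
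\]
By Proposition \ref{DtN}, this is a Lipschitz function of $n$, with constant at most $C\norm\varphi_{C^{2d+3}}$. Take for $\varphi$ the real and imaginary parts of $f(x,\theta)e^{-2\pi i\xi\cdot\theta}$. We find that $G_\xi$ is Lipschitz on $\pO$, with constant $L_\xi\le C(1+|\xi|)^{2d+3}$. The case $\xi=0$ shows that $\bar f$ is Lipschitz. Finally,
\[
|G_\xi(x)-G_\xi(y)|\le(2\norm{G_\xi}_{L^\infty})^{1/4}(L_\xi|x-y|)^{3/4},
\]
which gives \eqref{Gxi}.
\end{proof}

\section{Reduction to the boundary}

In this section $\Omega$ is an arbitrary bounded smooth domain.

\subsection{The conormal derivative of the Dirichlet corrector}

\begin{lemma}\label{point}
Let $x_0\in\pO$ and $n=n(x_0)$. Then
\[
\Big|n_j\,\big(n\cdot A^*(x_0/\e)\nabla\Phi_{\e,j}^{*\beta}(x_0)\big)-\rho^\beta(x_0/\e,n)\Big|\le C\e^{1/2},
\]
with $C$ independent of $x_0$.
\end{lemma}

\begin{proof}
Let $H=\{(x-x_0)\cdot n<0\}$ and $\ell(x)=((x-x_0)\cdot n)e^\beta$. Set
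\[
v_1(x)=n_j\Phi_{\e,j}^{*\beta}(x)-(x_0\cdot n)e^\beta,\qquad v_2(x)=\e\Psi_n^\beta\Big(\frac x\e,\frac{(x_0-x)\cdot n}\e\Big).
\]
These functions solve $\cL_\e^*v=0$ in $\Omega$ and in $H$, respectively. They equal $\ell$ on $\pO$ and on $\partial H$, respectively. By \eqref{Phi} and \eqref{Cj}, they satisfy $|v_i-\ell|\le C\e$ and $|\nabla v_i|\le C$ in their domains. It suffices to prove that $|\nabla(v_1-v_2)(x_0)|\le C\e^{1/2}$. Both functions vanish at $x_0$, as do their tangential derivatives, so only the normal derivative has to be estimated.

There is $r_0>0$, depending only on $\Omega$, such that $B=B(x_0-r_0n,r_0)\subset\Omega\cap H$. A point $y\in\partial B$ lies within $C|y-x_0|^2$ of both $\pO$ and $\partial H$. Therefore
\[
|v_1(y)-v_2(y)|\le|v_1(y)-\ell(y)|+|v_2(y)-\ell(y)|\le C\min\{\e,|y-x_0|^2\}.
\]
Let $x_s=x_0-sn$ with $0<s<r_0$. For $y\in\partial B$ we have $s\le|y-x_s|$, and so $|y-x_0|\le2|y-x_s|$. Applying \eqref{Poisson} in $B$, we get
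\[
\frac{|(v_1-v_2)(x_s)|}s\le C\int_{\partial B}\frac{\min\{\e,|y-x_0|^2\}}{|y-x_0|^d}\,d\sigma(y)\le C\int_0^\infty\frac{\min\{\e,r^2\}}{r^2}\,dr\le C\e^{1/2}.
\]
Now let $s\to0$.
\end{proof}

\subsection{Duality}
For $F\in C^\infty(\overline\Omega;\R^m)$, let $w_\e,w_0\in H_0^1(\Omega;\R^m)$ solve $\cL_\e^*w_\e=F$ and $\cL_0^*w_0=F$. Both are smooth up to the boundary, and
\begin{equation}\label{H2}
\norm{w_0}_{H^2(\Omega)}+\norm{\partial_nw_0}_{H^{1/2}(\pO)}\le C\norm F_{L^2(\Omega)}.
\end{equation}
We include a proof of the following estimate from \cite{KLS13}, to make clear that it needs no symmetry.

\begin{lemma}\label{H1}
We have $\norm{w_\e-w_0}_{L^2(\Omega)}+\norm{\nabla w_\e-\nabla\Phi_{\e,j}^{*\beta}\,\partial_jw_0^\beta}_{L^2(\Omega)}\le C\e\norm F_{L^2(\Omega)}$.
\end{lemma}

\begin{proof}
Let $z=w_\e-w_0-(\Phi_{\e,j}^{*\beta}-P_j^\beta)\partial_jw_0^\beta$, which belongs to $H_0^1$. By \eqref{Phi} and \eqref{H2}, it suffices to show that $\norm{\nabla z}_{L^2}\le C\e\norm{w_0}_{H^2}$.

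The function $\vartheta_j^\beta=\Phi_{\e,j}^{*\beta}-P_j^\beta-\e\chi_j^{*\beta}(x/\e)$ solves $\cL_\e^*\vartheta_j^\beta=0$, and \eqref{maxp} gives $|\nabla\vartheta_j^\beta|\le C\e/\dist(x,\pO)$. The periodic field $B_j^\beta=A^*\nabla(P_j^\beta+\chi_j^{*\beta})-\widehat A^*\nabla P_j^\beta$ is divergence free with mean zero. Hence its components can be written as $B_{ij}^{\alpha\beta}=\partial_l\Theta_{lij}^{\alpha\beta}$, with $\Theta$ smooth, periodic and antisymmetric in $(l,i)$. We have
\[
A_\e^*\nabla z=\big(A_\e^*\nabla w_\e-\widehat A^*\nabla w_0\big)-B_j^\beta(x/\e)\,\partial_jw_0^\beta-A_\e^*\nabla\vartheta_j^\beta\,\partial_jw_0^\beta+O(\e|\nabla^2w_0|).
\]
Pair this with $\nabla z$ and integrate over $\Omega$. The first term contributes zero. By the antisymmetry of $\Theta$, the second contributes
\[
\e\int_\Omega\Theta_{lij}^{\alpha\beta}(x/\e)\,\partial_l\partial_jw_0^\beta\,\partial_iz^\alpha.
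\]
By the equation for $\vartheta_j^\beta$ and Hardy's inequality, the third contributes at most
\[
C\int_\Omega|\nabla\vartheta|\,|\nabla^2w_0|\,|z|\le C\e\norm{\nabla^2w_0}_{L^2}\norm{\nabla z}_{L^2}.
\]
Ellipticity now gives the required bound.
\end{proof}

Define, on $\pO$,
\begin{equation}\label{Geps}
\cG_\e(x)=G(x,x/\e)-G_0(x)=\sum_{\xi\ne0}G_\xi(x)e^{2\pi i\xi\cdot x/\e}.
\end{equation}
The series converges uniformly by \eqref{Gxi}.

\begin{proposition}\label{dual}
The following two estimates hold:
\begin{align}
\norm{u_\e-u_0}_{L^2(\Omega)}&\le C\norm{\cG_\e}_{H^{-1/2}(\pO)}+C\e^{1/2},\label{up}\\
\norm{\cG_\e}_{H^{-1/2}(\pO)}&\le C\norm{u_\e-u_0}_{L^2(\Omega)}+C\e^{1/2}.\label{down}
\end{align}
\end{proposition}

\begin{proof}
Extend $f$ smoothly in $x$ to $\overline\Omega$. Let $f_\e(x)=\eta_\e(x)f(x,x/\e)$, where $\eta_\e$ is a cutoff that equals $1$ on $\pO$, vanishes where $\dist(x,\pO)\ge\e$, and satisfies $|\eta_\e|+\e|\nabla\eta_\e|\le C$. Then
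\begin{equation}\label{feps}
\norm{f_\e}_{L^2(\Omega)}+\e\norm{\nabla f_\e}_{L^2(\Omega)}\le C\e^{1/2}.
\end{equation}
Take $F$ as above, with $\norm F_{L^2}=1$. We test the equation for $w_\e$ with $u_\e-f_\e$, and the equation for $u_\e$ with $w_\e$. Together with Lemma \ref{H1} and \eqref{feps}, this gives
\begin{align*}
\int_\Omega u_\e\cdot F&=\int_\Omega f_\e\cdot F-\int_\Omega A_\e^*\nabla w_\e\cdot\nabla f_\e\\
&=-\int_\Omega\big(A_\e^*\nabla\Phi_{\e,j}^{*\beta}\cdot\nabla f_\e\big)\,\partial_jw_0^\beta+O(\e^{1/2})\\
&=-\int_\Omega A_\e^*\nabla\Phi_{\e,j}^{*\beta}\cdot\nabla\big(f_\e\,\partial_jw_0^\beta\big)+O(\e^{1/2}).
\end{align*}
In the last step we used \eqref{Phi}, \eqref{H2} and \eqref{feps}. Now integrate by parts. Since $\cL_\e^*\Phi_{\e,j}^{*\beta}=0$, and $\partial_jw_0^\beta=n_j\partial_nw_0^\beta$ on $\pO$, Lemma \ref{point} yields
\[
\int_\Omega u_\e\cdot F=-\int_{\pO}G(x,x/\e)\cdot\partial_nw_0\,d\sigma+O(\e^{1/2}).
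\]
For the homogenized problem, Green's formula and \eqref{fbar} give
\[
\int_\Omega u_0\cdot F=-\int_{\pO}\bar f\cdot(n\cdot\widehat A^*\nabla w_0)\,d\sigma=-\int_{\pO}G_0\cdot\partial_nw_0\,d\sigma.
\]
Thus, for every $F\in C^\infty(\overline\Omega;\R^m)$,
\begin{equation}\label{pair}
\Big|\int_\Omega(u_\e-u_0)\cdot F+\int_{\pO}\cG_\e\cdot\partial_nw_0\,d\sigma\Big|\le C\e^{1/2}\norm F_{L^2(\Omega)}.
\end{equation}
Estimate \eqref{up} follows from \eqref{pair} and \eqref{H2}.

For \eqref{down}, let $h\in C^\infty(\pO;\R^m)$. By the trace theorem there is a smooth $w_0$ with $w_0=0$ and $\partial_nw_0=h$ on $\pO$, and with $\norm{w_0}_{H^2}\le C\norm h_{H^{1/2}}$. Apply \eqref{pair} with $F=\cL_0^*w_0$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem \ref{general}]
The Lipschitz continuity of $\bar f$ is part of Proposition \ref{coeff}. By \eqref{Geps}, \eqref{mult} and \eqref{Gxi},
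\[
\norm{\cG_\e}_{H^{-1/2}(\pO)}\le C_N\sum_{\xi\ne0}|\xi|^{-N}\norm{e^{2\pi i\xi\cdot x/\e}}_{H^{-1/2}(\pO)}.
\]
Inserting this in \eqref{up} gives \eqref{transfer}.
\end{proof}

In the next two proofs we take $\omega=\xi/|\xi|$ and $\tau=2\pi|\xi|/\e$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{typek}, each norm on the right of \eqref{transfer} is at most $C\e^{1/k}|\ln\e|^{1/2}$, uniformly in $\xi\ne0$. Take $N=d+1$ and recall that $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{more}]
(i) The Gauss map has rank at least two everywhere. Near each point of $\pO$, two components of $n(x)$ can therefore be completed to a system of coordinates. If $a_\omega(x)\le t$, then $n(x)$ lies within $2t$ of $\omega$ or of $-\omega$. Hence $\sigma\{a_\omega\le t\}\le Ct^2$, uniformly in $\omega$. Since $\frac{2d}{4(d-1)}>\frac12$, Proposition \ref{sublevel} applies with $p=2$ and $b=1/2$. The claim follows from \eqref{transfer}.

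(ii) We have $a_\omega\ge|\xi|^{-1-\mu}\,\varkappa\circ n$. So Proposition \ref{sublevel} applies with $K=C|\xi|^{(1+\mu)p}$. Use \eqref{transfer} with $N>d+(1+\mu)p$.

(iii) By Remark \ref{weak}, each term of the series in \eqref{transfer} tends to zero. Apply dominated convergence.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Write $x=(x',x_d)$ and $x'=(x_1,x'')$.

\textbf{Step 1: The domain.} We need a domain of type $k$ whose boundary contains
\[
\Sigma=\{(x',x_1^k):x'\in(-1,1)^{d-1}\}.
\]
For $d=2$, extend this arc to a smooth Jordan curve whose curvature vanishes nowhere else, apart from one simple zero when $k$ is odd. At a simple zero of the curvature, the third derivative of the local graph is nonzero. So the enclosed domain $\mathcal D$ is of type $k$, and it is strictly convex if $k=2$.

For $d\ge3$, take a smooth convex body in $\R^{d-1}$ with a flat face in $\{x_1=0\}$, and let $s(x')$ be the signed distance to its boundary. After a large dilation of the body, $s=x_1$ on $[-1,1]^{d-1}$, and $s$ is smooth near the closure of
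\[
\Omega=\{x:(s(x'),x_d)\in\mathcal D\}.
\]
Through each point of $\pO$ passes a two-dimensional plane, spanned by $\nabla s$ and $e_d$, that contains the normal and locally meets $\pO$ in a congruent copy of $\partial\mathcal D$. Hence $\Omega$ is of type $k$.

\textbf{Step 2: A flux identity.} Let $n=n(0)$, so that $n=\pm e_d$. We claim that
\begin{equation}\label{flux}
\int_{\T^{d-1}}\rho^\beta(\theta',\theta_d,n)\cdot e^\alpha\,d\theta'=\widehat a_{dd}^{\beta\alpha}\qquad\text{for every }\theta_d.
\end{equation}
By \eqref{Psi}, $\rho^\beta=n\cdot X-n\cdot Y|_{t=0}$, where
\[
X=n_jA^*\nabla(P_j^\beta+\chi_j^{*\beta}),\qquad Y=n_jA^*D_nU^*_{n,\chi_j^{*\beta}}.
\]
Since $\dv X=0$, the average of $n\cdot X$ in $\theta'$ does not depend on $\theta_d$. It therefore equals the mean of $n\cdot X$ over $\T^d$, whose components are the right side of \eqref{flux}. Since $D_n\cdot Y=0$, the average of $n\cdot Y$ in $\theta'$ is constant along the lines $t\mapsto(\theta_d-tn_d,t)$. It is also square integrable on $\T\times\R_+$, so it vanishes. This proves \eqref{flux}.

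Let $f=\cos(2\pi y_d)e^1$. On $\Sigma$, the coefficients $G_\xi$ depend only on $x_1$. By \eqref{Gxi} and \eqref{flux}, the first component of $\cG_\e$ on $\Sigma$ is
\begin{equation}\label{expand}
\cG_\e^1=\widehat a_{dd}^{11}\cos(2\pi x_1^k/\e)+\sum_{\xi'\ne0}G_\xi^1(0)\,e^{2\pi i(\xi'\cdot x'+\xi_dx_1^k)/\e}+O(|x_1|^{3/4}).
\end{equation}

\textbf{Step 3: Testing at one scale.} Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Fix also $\psi\in C_c^\infty((-1,1)^{d-2})$ with integral $1$; if $d=2$, omit $\psi$. We show that, uniformly for $\e^{7/(8k)}\le r\le\e^{3/(4k)}$,
\begin{equation}\label{onescale}
\int\cG_\e^1\,\zeta(x_1/r)\psi(x'')\,dx'=\big(\widehat a_{dd}^{11}c_k+o(1)\big)\e^{1/k},
\end{equation}
where
\[
c_k=\int_\R\cos(2\pi s^k)\,ds=2(2\pi)^{-1/k}\,\Gamma\Big(1+\frac1k\Big)\cos\frac\pi{2k}>0.
\]
The first term of \eqref{expand} gives the right side of \eqref{onescale}, by the substitution $x_1=\e^{1/k}s$ and the fact that $r\e^{-1/k}\to\infty$. The last term contributes $O(r^{7/4})=o(\e^{1/k})$.

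In the sum, the terms with $|\xi|>\e^{-1/(4k)}$ contribute $O(\e)$ by \eqref{Gxi}. For each other term we integrate by parts once. If $\xi_l\ne0$ for some $2\le l\le d-1$, we do so in $x_l$. Otherwise $\xi_1\ne0$, and we do so in $x_1$. This is possible because, for small $\e$ and $|x_1|\le r$, the derivative $\xi_1+k\xi_dx_1^{k-1}$ has modulus at least $1/2$ and is monotone on each side of $0$. In both cases the term is $O(\e|G_\xi(0)|)$. This proves \eqref{onescale}.

\textbf{Step 4: Summing over scales.} Let $h(s)=\sum_r\zeta(s/r)$, where $r$ runs over the dyadic numbers in the range of Step 3. Their number $L$ is comparable to $|\ln\e|$. Let $r_-$ be the smallest and $r_+$ the largest. Then
\[
|\widehat h(\eta)|\le C\sum_r\frac r{(1+r|\eta|)^2}\le C\min\{r_+,\ |\eta|^{-1},\ r_-^{-1}|\eta|^{-2}\},
\]
so $\norm h_{H^{1/2}(\R)}^2\le CL$. Test $\cG_\e^1$ against $h(x_1)\psi(x'')$ divided by the smooth area element of $\Sigma$. Since $\widehat a_{dd}^{11}>0$, summing \eqref{onescale} gives $cL\e^{1/k}\le CL^{1/2}\norm{\cG_\e}_{H^{-1/2}}$. By \eqref{down},
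\[
\norm{u_\e-u_0}_{L^2(\Omega)}\ge c\,\e^{1/k}|\ln\e|^{1/2}-C\e^{1/2}.
\]
As $k\ge2$, the last term can be absorbed when $\e$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
By \eqref{feps} and the energy estimate, $\norm{u_\e-u_0}_{H^1(\Omega)}\le C\e^{-1/2}$. The trace inequality $\norm v_{L^2(\pO)}^2\le C\norm v_{L^2(\Omega)}\norm v_{H^1(\Omega)}$ then gives
\[
\norm{u_\e-u_0}_{L^2(\Omega)}\ge c\,\e^{1/2}\int_{\pO}|f(x,x/\e)-\bar f(x)|^2\,d\sigma.
\]
Expand $|f(x,y)-\bar f(x)|^2$ in a Fourier series in $y$. By Remark \ref{weak}, the integral converges to $\int_{\pO}\int_{\T^d}|f(x,y)-\bar f(x)|^2\,dy\,d\sigma$, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(iii)]
Take
\[
a_{ij}^{11}=a_{ij}^{22}=\delta_{ij},\qquad a_{ij}^{12}=\cos(2\pi y_d)\,\delta_{ij},\qquad a_{ij}^{21}=0.
\]
Then \eqref{ell} holds with $\lambda=1/2$. The only nonzero adjoint corrector is $\chi_d^{*1}=-(2\pi)^{-1}\sin(2\pi\theta_d)e^2$, and $\cL_0=-\Delta$. For $n=(n',n_d)$, direct substitution in \eqref{lift} shows that
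\[
U^*_{n,\chi_d^{*1}}=-(2\pi)^{-1}\sin\big(2\pi(\theta_d+n_dt)\big)\,e^{-2\pi|n'|t}\,e^2.
\]
Hence \eqref{rho} gives
\[
\rho^1=e^1+\big(|n'|^2\cos2\pi\theta_d+n_d|n'|\sin2\pi\theta_d\big)e^2,\qquad\rho^2=e^2.
\]
For $f=\sin(2\pi y_d)e^2$ on the unit sphere, \eqref{fbar} becomes $\bar f(x)=\frac12x_d|x'|\,e^1$. This function is not differentiable at $\pm e_d$.
\end{proof}

\subsection{Higher order convergence}
As in \cite{GM12,Z}, a rate for \eqref{DP} yields a refined expansion for non-oscillating data.

\begin{theorem}
Let $A$ and $\Omega$ be as in Theorem \ref{main}, and let $g\in C^\infty(\pO;\R^m)$. Let $v_\e$ and $v_0$ solve $\cL_\e v_\e=0$ and $\cL_0v_0=0$ in $\Omega$, with boundary values $g$. Then there is $v^{\rm bl}\in H^1(\Omega;\R^m)$, independent of $\e$, such that
\[
\norm{v_\e-v_0-\e\chi(x/\e)\nabla v_0-\e v^{\rm bl}}_{L^2(\Omega)}\le C\e^{1+1/k}|\ln\e|^{1/2}.
\]
Under the hypothesis of Theorem \ref{more}(i), the right side may be replaced by $C\e^{3/2}$.
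\end{theorem}

\begin{proof}
The usual two-scale computation \cite{BLP} provides smooth periodic tensors $\Upsilon$ and $\Xi$ such that
\[
\widetilde v_\e=v_0+\e\chi(x/\e)\nabla v_0+\e^2\Upsilon(x/\e)\nabla^2v_0
\]
satisfies $\cL_\e\widetilde v_\e=-\e\,\Xi(x/\e)\nabla^3v_0+O(\e^2)$ uniformly in $\Omega$. Let $\overline\Xi$ be the mean of $\Xi$, and put $f(x,y)=-\chi(y)\nabla v_0(x)$. Since $\Xi-\overline\Xi$ is the divergence of a smooth periodic field, the function $r_\e=(v_\e-\widetilde v_\e)/\e$ solves
\[
\cL_\e r_\e=\overline\Xi\,\nabla^3v_0+R_\e\quad\text{in }\Omega,\qquad r_\e=f(x,x/\e)+O(\e)\quad\text{on }\pO,
\]
where $\norm{R_\e}_{H^{-1}(\Omega)}\le C\e$. By the energy estimate and \eqref{maxp}, the two remainders contribute $O(\e)$ to $r_\e$ in $L^2(\Omega)$.

Let $v^{\rm bl}$ solve $\cL_0v^{\rm bl}=\overline\Xi\,\nabla^3v_0$ with boundary values $\bar f$. To estimate $r_\e-v^{\rm bl}$, apply Lemma \ref{H1}, with $A$ in place of $A^*$, to the part of $r_\e$ produced by $\overline\Xi\,\nabla^3v_0$. Apply Theorem \ref{main} or Theorem \ref{more}(i) to the part produced by $f$.
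\end{proof}

\end{document}
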